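\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Norm}{N}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
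\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\br}{\mathscr{B}}
\newcommand{\Nloc}{N_{\mathrm{loc}}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\leg}[2]{\Big(\frac{#1}{#2}\Big)}

\title{Sharp bounds for fibrations in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loughran and Smeets gave an upper bound for the number of everywhere locally solvable fibres in a family of varieties over $\PP^n$, and conjectured that it is sharp under natural conditions. We prove the matching lower bound, over any number field and for arbitrary fibres, when the divisor which governs the problem has strict normal crossings and $n$ is large in terms of its degree. In this range we determine exactly when their bound is sharp, and we save a power of the height whenever it is not.
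\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How often is a member of a family of varieties everywhere locally solvable? Let $k$ be a number field of degree $\kappa$. By a \emph{fibration} we mean a dominant morphism $\pi:X\to\PP^n_k$ with geometrically integral generic fibre, where $X$ is smooth, proper and irreducible. Write $H$ for the usual height relative to $k$, and put
$$\Nloc(\pi,B)=\#\{x\in\PP^n(k): x\in\pi(X(\mathbf{A}_k)),\ H(x)\le B\}.$$
For a prime divisor $D\subset\PP^n_k$, the absolute Galois group of $k(D)$ permutes the geometric components of multiplicity one of the fibre over the generic point of $D$. Let $\delta_D(\pi)$ be the proportion of elements which fix at least one of them. The main theorem of Loughran and Smeets \cite[Thm.~1.2]{LS16}, which extends work of Serre \cite{Ser90}, is the bound
\begin{equation}\label{eqn:LS}
\Nloc(\pi,B)\ll\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}},\qquad \Delta(\pi)=\sum_D(1-\delta_D(\pi)).
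\end{equation}
Their conjecture \cite[Conj.~1.6]{LS16}, in the form used in \cite{LM19,LRS22}, is that \eqref{eqn:LS} is sharp under the following two conditions.
\begin{itemize}
\item[(M)] The fibre over each codimension one point has an irreducible component of multiplicity one.
\item[(S)] There is an everywhere locally solvable fibre over a rational point along which $\pi$ is smooth.
\end{itemize}

We begin with a special case of our result. Let $D(\pi)$ be the union of the finitely many prime divisors $D$ with $\delta_D(\pi)<1$, and put
$$C(d,\kappa)=(4d)^{d+1}\,2^{8\kappa d+4}.$$

\begin{theorem}\label{thm:snc}
Let $\pi:X\to\PP^n_k$ be a fibration satisfying {\rm(M)} and {\rm(S)}. Suppose that $D(\pi)$ is a strict normal crossings divisor of degree $d$ and that $n\ge C(d,\kappa)+d$. Then
$$\Nloc(\pi,B)\asymp\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}\qquad\text{as }B\to\infty.$$
\end{theorem}

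Nothing is assumed about the smooth fibres, the splitting fields of the singular fibres, or the degenerations away from $D(\pi)$. The bound for $n$ does not depend on any of these.

The general statement allows singularities. Let $F_1,\dots,F_r$ be irreducible forms over $k$ defining the components of $D(\pi)$, of degrees $d_1,\dots,d_r$, and let $d=\sum d_j$. Let $\Sigma(F)\subset\Aff^{n+1}$ be the locus where the Jacobian matrix of $F=(F_1,\dots,F_r)$ has rank less than $r$. Write $\sigma(F)$ for its codimension, with $\sigma(F)=\infty$ if it is empty.

\begin{theorem}\label{thm:main}
Let $\pi:X\to\PP^n_k$ be a fibration with $\sigma(F)\ge C(d,\kappa)$.
\begin{enumerate}
\item If {\rm(M)} and {\rm(S)} hold, then $\Nloc(\pi,B)\asymp B^{n+1}/(\log B)^{\Delta(\pi)}$.
\item If either of them fails, then $\Nloc(\pi,B)\ll B^{n+1-1/(8\kappa^2)}$.
\end{enumerate}
\end{theorem}

When the $F_j$ are independent linear forms the hypothesis holds for every $n$. The theorem also answers Serre's question \cite{Ser90} on the order of magnitude, for arbitrary Brauer classes in this range.

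\begin{corollary}\label{cor:Serre}
Let $U\subset\PP^n_k$ be a dense open subset and $\br\subset\Br U$ a finite subgroup which vanishes at some point of $U(k)$. Let $F_1,\dots,F_r$ define the prime divisors along which $\br$ ramifies, let $d$ be their total degree, and suppose that $\sigma(F)\ge C(d,\kappa)$. Then
$$\#\{x\in U(k):H(x)\le B,\ b(x)=0\text{ for all }b\in\br\}\asymp\frac{B^{n+1}}{(\log B)^{\Delta(\br)}},$$
where $\Delta(\br)=\sum_D(1-1/|\partial_D\br|)$ and $\partial_D$ is the residue map.
\end{corollary}

For arbitrary fibres, the conjecture was proved when $\Delta(\pi)=0$ in \cite[Thm.~1.3]{LS16}, and by Loughran and Matthiesen \cite{LM19} when $k=\QQ$, $n=1$ and $D(\pi)$ consists of rational points. Special families are treated in \cite{Hoo93,Guo95,Sof16,Lou18,LRS22,KPSS25,CKR25}, among others. The closest results are due to Destagnol, Lyczak and Sofos \cite{DLS25}, Da Silva \cite{DaS25} and Sofos \cite{Sof26}. They consider quaternion symbols over $\QQ$ built from a non-singular system of polynomials of equal degree in many variables. For those families they obtain asymptotic formulae, with far fewer variables than we require.

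In those three papers, solvability depends only on the values of the polynomials, so the circle method reduces the problem to a linear one. For a general fibration there is no such reduction. Solvability at a prime $\fp\mid F_j(x)$ depends on the Frobenius of $x\bmod\fp$ in a cover of $\{F_j=0\}$, which may be non-abelian and ramified along a divisor of any degree. Moreover, the product of these primes is in general much larger than $x$. We restrict to values $F_j(x)$ without large prime factors, and carry out the $q$-analogue of van der Corput's method \cite{HB78,GR90} \emph{inside the level sets of $F$}. This leads to Gowers norms relative to a variety, which we bound by a monodromy argument. For Gowers norms of trace functions on the affine line see \cite{FKM13}; counts of configurations in varieties of high rank over finite fields are used in \cite{KZ18}.

The original statement of \cite[Conj.~1.6]{LS16} asks only for some everywhere locally solvable fibre. Loughran and Matthiesen \cite[\S1.1]{LM19} point out that (S) is necessary. We show that it does not follow from the original hypotheses, so that the conjecture is false as first stated.

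\begin{proposition}\label{prop:counter}
There is a fibration $\pi:X\to\PP^1_\QQ$ which satisfies {\rm(M)} and has an everywhere locally solvable fibre, but for which $\Nloc(\pi,B)$ is bounded.
\end{proposition}

We do not prove the corrected conjecture without the hypothesis on $\sigma(F)$, and our method does not give an asymptotic formula.

The geometry of cubes in level sets is studied in \S\ref{sec:geometry}, and integral cubes are counted in \S\ref{sec:circle}. The theorems are proved in \S\ref{sec:proofs}. Examples, including Proposition \ref{prop:counter}, are given in \S\ref{sec:examples}.

\subsection*{Notation}
We write $\OO$ for the ring of integers of $k$ and $k_\infty=k\otimes_\QQ\RR$. The absolute norm of an ideal is $\Norm\fa$, and $\FF_\fp$ is the residue field at $\fp$. For a vector over a number field, $|x|$ is the largest absolute value of a conjugate of a coordinate. An element is \emph{balanced} if all its conjugates have the same order of magnitude. We put $\mathrm{e}(t)=e^{2\pi it}$ and $[u]=\{1,\dots,u\}$, and $\|\cdot\|$ is the distance to the nearest integer vector.

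\section{Cubes in level sets}\label{sec:geometry}

The aim of this section is Proposition \ref{prop:tower}, which will allow us to replace an arbitrary cover of $\{F_j=0\}$ by a Kummer cover. In \S\ref{sec:rank} and \S\ref{sec:monodromy} the ground field is algebraically closed of characteristic zero.

\subsection{Systems with small singular locus}\label{sec:rank}
For any system of polynomials $g$, define $\Sigma(g)$ and $\sigma(g)$ as in the introduction.

\begin{lemma}\label{lem:Lefschetz}
Let $g_1,\dots,g_R$ be non-constant polynomials in $N$ variables whose leading forms $g^+$ satisfy $\sigma(g^+)\ge R+3$. Then $V=\{g=0\}$ is integral of dimension $N-R$, and $V^\sm=V\setminus\Sigma(g)$ is non-empty and simply connected.
\end{lemma}
\begin{proof}
If $\Sigma(g^+)$ is empty, then the $g_j$ have degree one and $V$ is an affine space. Otherwise $N\ge R+3$. Let $\overline V\subset\PP^N$ be defined by the homogenised equations, and let $H_\infty$ be the hyperplane at infinity. The locus in $\overline V$ where the Jacobian drops rank meets $H_\infty$ inside $\PP(\Sigma(g^+))$, so it has dimension at most $N-R-3$. Thus $\overline V$ is a normal complete intersection of positive dimension, hence integral. It is not contained in $H_\infty$, since $g^+$ also defines a complete intersection.

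A general linear subspace of dimension $R+2$ avoids these degenerate loci and cuts $\overline V$ in a smooth surface transversal to $H_\infty$. Let $V'$ be the affine part of this surface. By Bertini's theorem \cite[Thm.~6.3]{Jou83}, a connected finite \'etale cover of $V^\sm$ stays connected over a general $V'$. It therefore suffices to show that $V'$ is simply connected, and we may work over $\mathbb{C}$. By Ehresmann's theorem for pairs, we may replace the equations of $V'\subset\Aff^{R+2}$ by general ones of the same degrees. A general hyperplane section of a smooth quasi-projective variety of dimension at least three has the same fundamental group \cite[Part II, \S1.2]{GM88}. We apply this $R$ times, starting from $\Aff^{R+2}$.
\end{proof}

Let $f=(f_1,\dots,f_R)$ be forms of degrees $e_j\ge1$ in $N$ variables, and put $V_m=\{f=m\}$. For $h=(h_1,\dots,h_u)$ and $I\subset[u]$ write $x_I=x+\sum_{l\in I}h_l$. We call $(x,h)$ a \emph{$u$-cube} in $V_m$ if all its vertices $x_I$ lie in $V_m$. Define
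$$G_{j,I}(x,h)=\sum_{J\subset I}(-1)^{|I\setminus J|}f_j(x_J).$$
This is the sum of those monomials of $f_j(x_{[u]})$ which involve $h_l$ exactly when $l\in I$. It vanishes if $|I|>e_j$, and is independent of $x$ if $|I|=e_j$. Let $G$ be the system of the $G_{j,I}$ with $|I|\le e_j$. The cubes in $V_m$ are defined by $G=(m,0)$, that is, by $G_{j,\emptyset}=m_j$ and $G_{j,I}=0$ for $I\ne\emptyset$.

\begin{lemma}\label{lem:rank}
The system $G$, and the system $(G_{j,I}(0,h))_{1\le|I|\le e_j}$ in the variables $h$, both have $\sigma\ge\sigma(f)-2^uR$.
\end{lemma}
\begin{proof}
There are at most $2^uR$ polynomials in either system. It is therefore enough to show that the critical locus of each non-trivial linear combination $g$ has codimension at least $\sigma(f)$. Let $e$ be the largest degree which occurs with a non-zero coefficient, and let $g^+$ be the part of $g$ of degree $e$. On looking at infinity, we see that it suffices to treat $g^+$.

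On the subspace $x=c_0y$, $h_l=c_ly$ we have $G_{j,I}=\gamma_{j,I}(c)f_j(y)$. For fixed $j$, the polynomials $\gamma_{j,I}$ are non-zero and have no monomial in common. For $I\ne\emptyset$ this remains true when $c_0=0$. So for general $c$, with $c_0=0$ in the second case, $g^+$ restricts to a non-trivial combination of the $f_j$ of degree $e$. If $e=1$ and $\sigma(f)>0$, then $g^+$ has no critical point. If $e\ge2$, its critical locus is a cone whose intersection with the subspace lies in $\Sigma(f)$. The codimension of this cone is thus at least $\sigma(f)$.
\end{proof}

\subsection{Independence of covers}\label{sec:monodromy}

\begin{definition}
A \emph{test family} for a smooth irreducible variety $V$ is an irreducible variety $\cC$ with morphisms $v_1,\dots,v_s:\cC\to V$ having the following property. For all $a$ and all $x\in V$, the fibre $v_a^{-1}(x)$ is irreducible, contains a point at which $v_a$ is smooth, and dominates $V$ under each $v_b$ with $b\ne a$.
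\end{definition}

\begin{lemma}\label{lem:test}
The following are test families.
\begin{enumerate}
\item For $V_m^\sm$, provided that $\sigma(f)\ge2^{u+1}R+3$: the $u$-cubes with vertices in $V_m^\sm$, with the maps $x_I$.
\item For $\Gm$: the open set of $(x,h,b,b')\in\Aff^{u+3}$ on which the functions $bx_I$ and $b'x_I$ are all non-zero, with these functions as maps.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemmas \ref{lem:Lefschetz} and \ref{lem:rank}, the variety of cubes in $V_m$ is integral. By symmetry we need only consider the vertex $x$. For fixed $x$, the cubes are defined by the $G_{j,I}(x,h)$ with $I\neq\emptyset$, whose leading forms in $h$ are the $G_{j,I}(0,h)$. The same lemmas show that this fibre is integral, and that the Jacobian in $h$ has full rank somewhere on it. Finally, let $l\in I$ and $x'\in V_m$. Taking $h_l=x'-x$ and the other shifts zero gives a cube with $x_I=x'$. This proves (1).

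For (2), the hypersurface $bx_I=\lambda\neq0$ is smooth and irreducible, and the other functions are non-constant on it. The same holds with $b'$ in place of $b$.
\end{proof}

\begin{lemma}\label{lem:monodromy}
Let $\cC$ be a test family for $V$, let $U\subset V$ be dense and open, and let $Y\to U$ be a torsor under a finite group $\Gamma$. Suppose that the image $\Gamma_0$ of $\ker(\pi_1(U)\to\pi_1(V))$ is normal in $\Gamma$. Let $\cC^\circ$ be the smooth locus of $\bigcap_av_a^{-1}(U)$. For $T\subset[s]$, let $\cC_T$ be the fibre product over $\cC^\circ$ of the $v_a^*Y$ for $a\in T$ and the $v_a^*(Y/\Gamma_0)$ for $a\notin T$. Then $\cC_T\to\cC_\emptyset$ induces a bijection on irreducible components.
\end{lemma}
\begin{proof}
It suffices to show that the image $\Gamma'$ of $\pi_1(\cC^\circ)$ in $\Gamma^s$ contains $\Gamma_0^s$. By purity, $\Gamma_0$ is generated by the inertia groups at the prime divisors $E\subset V\setminus U$, together with their conjugates under $\pi_1(U)$.

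Fix $a$ and $E$. Take a general point $x\in E$ and a general point of $v_a^{-1}(x)$. At this point $v_a$ is smooth, and the other $v_b$ take values in $U$. Hence $\Gamma'$ contains an inertia group at $E$, placed in the $a$th factor. Since the fibres of $v_a$ are irreducible, the map $\pi_1(\cC^\circ)\to\pi_1(U)$ induced by $v_a$ is surjective. So $\Gamma'$ also contains all the required conjugates.
\end{proof}

\subsection{Reduction to Kummer covers}
Let $\FF$ be a finite field. For a real function $t$ on the $\FF$-points of an affine variety $V\subset\Aff^N$, let $\langle t\rangle_{V,u}$ be the mean of $\prod_{I\subset[u]}t(x_I)$ over the $u$-cubes in $V(\FF)$. When $V$ is an affine space this is the $2^u$th power of the Gowers norm, and is non-negative.

Covers defined over a number field $L$ will be spread out over a ring of $S$-integers. For such a cover $Y\to U$ and a prime $\fP$ of $L$, let $\nu_Y(x)$ be the number of $\FF_\fP$-points of $Y$ above the $\FF_\fP$-point $x$. We put $\nu_Y(x)=0$ if $x\notin U$.

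Let $F_1,\dots,F_r$ be forms over $k$ with $\sigma(F)\ge2^{u+1}r+3$, and fix $j$. The cone $\{F_j=0\}$ is geometrically integral by Lemma \ref{lem:Lefschetz}. Let $\TT\cong\Gm^{r-1}$ be the set of $m\in\Aff^r$ with $m_j=0$ and all other coordinates non-zero.

\begin{proposition}\label{prop:tower}
Let $Y\to U$ be a connected Galois \'etale cover of a dense open subset of $\{F_j=0\}$ over $\bar k$. After shrinking $U$, there are a dense open set $U'\subset\TT$ containing $F(U)$, finite \'etale covers $Z_0\to Z_1\to\dots\to Z_r\to U'$ with $Z_j=Z_{j-1}$, and an integer $\ell\geq 1$ with the following properties. For every sufficiently large number field $L$ and almost all primes $\fP$ of $L$:
\begin{enumerate}
\item For each $m\in\FF_\fP^r$ with $m_j=0$, we have $\langle\nu_Y-\nu_{Z_0}(m)\rangle_{V_m,u}\ll\Norm\fP^{-1/2}$.
\item Let $i\ne j$, fix all coordinates of $m$ except $m_i$, and regard $t=\nu_{Z_{i-1}}-\nu_{Z_i}$ as a function of $m_i$. Then the mean of $\langle t(b\,\cdot)\,t(b'\,\cdot)\rangle_{\Aff^1,4u}$ over $b,b'\in\FF_\fP$ is $O(\Norm\fP^{-1/2})$.
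\item If the coordinates of $m\in U'(\FF_\fP)$ are $\ell$th powers, then $\nu_{Z_r}(m)\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that the data of Lemma \ref{lem:monodromy} form the geometric generic fibre of a family over an integral base of finite type over $\ZZ$. After shrinking the base, the bijection on geometric components holds in every fibre \cite[\S9.7]{EGA}. The Lang--Weil estimates then give $\#\cC_T(\FF)=\#\cC_\emptyset(\FF)+O(|\FF|^{\dim\cC-1/2})$, uniformly over the $\FF$-points of the base. Expanding the product, we obtain
\begin{equation}\label{eqn:LW}
\sum_{c\in\cC^\circ(\FF)}\prod_{a=1}^s(\nu_Y-\nu_{Y/\Gamma_0})(v_a(c))=\sum_{T\subset[s]}(-1)^{s-|T|}\#\cC_T(\FF)\ll|\FF|^{\dim\cC-1/2}.
\end{equation}
Changing the functions on a proper closed subset of bounded degree does not affect this bound. We may therefore shrink $U'$, and $U$ with it, at each stage below. Over the removed part of the base the functions in (1) and (2) vanish.

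Let $\Gamma_0$ be the monodromy group of $Y$ over the geometric generic fibre of $F:U\to\TT$. It is normal in the Galois group, and $Y/\Gamma_0$ is the pull-back of a connected Galois cover $Z_0$ of an open subset of $\TT$. The geometric generic fibre $V_m^\sm$ is simply connected, so this $\Gamma_0$ is the group of Lemma \ref{lem:monodromy}. Now (1) follows from Lemma \ref{lem:test}(1) and \eqref{eqn:LW}.

For $i\ne j$, let $\Omega_i$ be the algebraic closure of $\bar k(m_{i'}:i'\ne i,j)$, and let $K_i$ be obtained from $\Omega_i$ by adjoining all roots of $m_i$. This is a Galois extension of $\bar k(\TT)$. It is also the maximal extension of $\Omega_i(m_i)$ which is unramified over $\Gm$. Define $Z_i$ by $\bar k(Z_i)=\bar k(Z_{i-1})\cap K_i$. Then $Z_i=Z_{i-1}/\Gamma_0$, where $\Gamma_0$ is now the group of Lemma \ref{lem:monodromy} for $V=\Gm$ over $\Omega_i$. So (2) follows from Lemma \ref{lem:test}(2) and \eqref{eqn:LW}.

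The equation of any prime divisor of $\TT$ involves some $m_i$, and $K_i$ is then unramified at that divisor. By purity, $Z_r$ extends to an \'etale cover of $\TT$. It is therefore a quotient of the $\ell$th power map for some $\ell$, which gives (3).
\end{proof}

\section{Counting integral cubes}\label{sec:circle}

In this section we bound sums of products of periodic functions over level sets (Proposition \ref{prop:vdC}). For this we need to count cubes whose edges are divisible by large moduli. We follow Birch \cite{Bir62}, treating unequal degrees as in \cite{BHB17} and unequal boxes as in \cite{Sch14}. We give the details, as uniformity in the moduli is essential.

Fix $u\geq 1$, and forms $f_1,\dots,f_R\in\ZZ[x_1,\dots,x_N]$ of degrees $1\le e_j\le d$. We allow $R=0$. Put
$$\rho=2^uR+2,\qquad A=(4d)^d\rho,\qquad\tau=4d\rho,$$
and assume that
\begin{equation}\label{eqn:rank}
\sigma(f)\ge\tau A=(4d)^{d+1}\rho^2.
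\end{equation}
Let $P$ be large, let $0\le i\le u$, and let $q_1,\dots,q_i\le P^{1/2}$ be positive integers. For $I\subset[i]$ with $|I|\le e_j$, put $q_I=\prod_{l\in I}q_l$ and
$$G^q_{j,I}(x,h)=q_I^{-1}G_{j,I}(x,q_1h_1,\dots,q_ih_i),\qquad M_{j,I}=P^{e_j}/q_I.$$
These are $R'\le2^uR$ forms with integer coefficients in $z=(x,h)\in\ZZ^{N'}$, where $N'=N(i+1)$. Put $P_0=P$ and $P_l=P/q_l$, and write $z/\mathbf P=(x/P_0,h_1/P_1,\dots,h_i/P_i)$. Then $G^q_{j,I}(z)=M_{j,I}G_{j,I}(z/\mathbf P)$.

Let $w$ be a smooth compactly supported function on $\RR^{N'}$. Let $\psi$ be a function on $\ZZ^{N'}$ of period $Q$, with $|\psi|\le1$. Implied constants in this section depend only on $f$, $N$, $d$, $u$ and $w$.

\subsection{The Weyl estimate}
For $\alpha\in(\RR/\ZZ)^{R'}$ define
$$E(\alpha)=(P_0\cdots P_i)^{-N}\sum_zw(z/\mathbf P)\psi(z)\,\mathrm{e}(\alpha\cdot G^q(z)).$$
Let $\fM(Y)$ be the set of $\alpha$ for which some integer $1\le b\le Y$ satisfies $\|b\alpha_{j,I}\|\le Y/M_{j,I}$ for all $j,I$.

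\begin{lemma}\label{lem:Weyl}
If $Q^A\le Y\le P^{1/4}$ and $\alpha\notin\fM(Y)$, then $E(\alpha)\ll Y^{-\tau}$.
\end{lemma}
\begin{proof}
Put $\sigma=\tau A$ and $T=Y^{2^d/A}\ge Q$. Suppose that $|E(\alpha)|\ge C_0Y^{-\tau}=C_0T^{-\sigma/2^d}$ with $C_0$ large. Then $T$ is large too. Define $a_d=0$ and $a_{e-1}=2d(a_e+1)+2^uRd$, so that $a_0\le A/2^d$. We prove by descending induction on $e$ that
\begin{equation}\label{eqn:induction}
\text{some $1\le b\le T^{a_e}$ satisfies $\|b\alpha_{j,I}\|\le T^{a_e}/M_{j,I}$ whenever $e_j>e$.}
\end{equation}
The case $e=d$ is empty, and the case $e=0$ gives $\alpha\in\fM(Y)$.

Assume \eqref{eqn:induction} for some $e\ge1$. Split the sum into classes $z=z_0+bQz'$, and use a smooth partition of unity to confine $z/\mathbf P$ to boxes of side $O(T^{-a_e})$. On each piece, the forms of degree greater than $e$ contribute a smooth factor whose derivatives are bounded at the scale of the box. Put $P'_l=P_l/(bQT^{a_e})\ge T$. For one of the pieces we obtain
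$$|E(\alpha)|\ll(P'_0\cdots P'_i)^{-N}\Big|\sum_{z'}w'(z'/\mathbf P')\,\mathrm{e}(g(z'))\Big|.$$
Here $w'$ has bounded support and bounded derivatives of each order, and $g$ is a polynomial of degree at most $e$ whose part of degree $e$ is $(bQ)^e\sum_{e_j=e}\sum_I\alpha_{j,I}G^q_{j,I}$.

We may suppose that some $f_j$ has degree $e$. Fix $I$ with $|I|\le e$. Make a list of $e$ blocks of variables, consisting of $x$ repeated $e-|I|$ times and the $h_l$ with $l\in I$. Order it so that the corresponding lengths $P_l'$, which we call $U_1,\dots,U_e$, are non-decreasing. Their product is $M_{j,I}/(bQT^{a_e})^e$. Let $\Gamma_j(v_1,\dots,v_e)=\partial_{v_1}\cdots\partial_{v_e}f_j$. Differentiating once in each listed block sends $G^q_{j,I}$ to $\Gamma_j$, and sends $G^q_{j,I'}$ to zero for $I'\ne I$. For $v=(v_1,\dots,v_{e-1})$, let $\Gamma(v)\in\RR^N$ be the vector of coefficients of the linear form
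$$(bQ)^e\sum_{e_j=e}\alpha_{j,I}\Gamma_j(v,\cdot).$$

Suppose that $e\ge2$. Weyl differencing in the first $e-1$ blocks, followed by Poisson summation in the last, gives
$$|E(\alpha)|^{2^{e-1}}\ll(U_1\cdots U_{e-1})^{-N}\sum_{|v_a|\ll U_a}\ \prod_{\mu=1}^N\big(1+U_e\|\Gamma(v)_\mu\|\big)^{-2}.$$
Divide $(\RR/\ZZ)^N$ into boxes of side $\varepsilon$, where $\varepsilon$ is a small constant times $1/U_e$, and subtract values of $v_1$ which land in the same box. This bounds the sum by a constant times the number of $v$ with $|v_a|\ll U_a$ and $\|\Gamma(v)\|<\varepsilon$.

We now use Davenport's shrinking lemma \cite[Lem.~12.6]{Dav05}. For a real symmetric matrix $\Theta$, numbers $U\ge 1>\varepsilon$ with $U\varepsilon\le1$, and $0<Z\le1$, it states that
$$\#\{|y|<ZU:\|\Theta y\|<Z\varepsilon\}\gg Z^N\#\{|y|<U:\|\Theta y\|<\varepsilon\},$$
where $y$ runs over $\ZZ^N$. Apply this to $v_1,\dots,v_{e-1}$ in turn. We find $\gg C_0T^{N(e-1)-\sigma}$ tuples $v$ with
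\begin{equation}\label{eqn:shrunk}
|v|\le T,\qquad\|\Gamma(v)\|\ll T^{e-1}/(U_1\cdots U_e).
\end{equation}
The $v$ for which the linear forms $\Gamma_j(v,\cdot)$ with $e_j=e$ are dependent form a cone which meets the diagonal inside $\Sigma(f)$. This cone has codimension at least $\sigma$, so it contains $O(T^{N(e-1)-\sigma})$ of our tuples. As $C_0$ is large, some $v$ in \eqref{eqn:shrunk} lies outside it. Cramer's rule then gives an integer $b_I$ with
\begin{equation}\label{eqn:bI}
1\le b_I\ll T^{Rd},\qquad\|b_I(bQ)^e\alpha_{j,I}\|\ll T^{Rd}(bQT^{a_e})^e/M_{j,I}\quad(e_j=e).
\end{equation}
If $e=1$, then $v$ is empty and Poisson summation gives $E(\alpha)\ll(1+U_1\|\Gamma\|)^{-\sigma}$. Hence $\|\Gamma\|\le T/U_1$. The linear $f_j$ are independent, so \eqref{eqn:bI} holds in this case too.

The integer $(bQ)^e\prod_Ib_I$ now satisfies \eqref{eqn:induction} for $e-1$.
\end{proof}

\subsection{The asymptotic formula}
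Put $\Pi_i=(P_0\cdots P_i)^N/\prod_{j,I}M_{j,I}$.

\begin{proposition}\label{prop:circle}
Suppose that $Q\le P^{1/(9A)}$ and that $\psi=\prod_p\psi_p$, where the period of $\psi_p$ is the $p$-part of $Q$. Then for all $m\in\ZZ^{R'}$ we have
$$\sum_{G^q(z)=m}w(z/\mathbf P)\psi(z)=\Pi_i\Big(\fJ(m/M)\prod_p\fS_p(m)+O(P^{-1/8})\Big).$$
Here $\fJ$ is the density of the push-forward of $w\,dz$ by $G$, and $\fS_p$ is the density on $\ZZ_p^{R'}$ of the push-forward of $\psi_p\,dz$ by $G^q$. These densities are continuous. If $\psi_p=1$, then $\fS_p=1+O(p^{-2})$. Moreover, $G^q\equiv m\bmod p$ has $p^{N'-R'}(1+O(p^{-2}))$ solutions.
\end{proposition}
\begin{proof}
Put $Y_0=P^{1/8}$. The major arcs consist of the points $\alpha=a/b+\beta/M$ with $b\le Y_0$, $\gcd(a,b)=1$ and $|\beta|\le Y_0$. They contain $\fM(Y_0)$, and they are disjoint since $M_{j,I}\ge P^{1/2}$. The set $\fM(Y)$ has measure $O(Y^{R'+1}/\prod M_{j,I})$, and $\prod M_{j,I}\le P^{\tau/4-1}$. Applying Lemma \ref{lem:Weyl} for dyadic $Y$ between $Y_0$ and $P^{1/4}$ shows that the integral of $|E|$ over the minor arcs is $O(Y_0^{-1}/\prod M_{j,I})$.

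On the major arcs, Poisson summation gives $E(\alpha)=S(a/b)J(\beta)$ up to an error smaller than any power of $1/P$, where
$$S(a/b)=(bQ)^{-N'}\sum_{z\bmod bQ}\psi(z)\,\mathrm{e}\Big(\frac{a\cdot G^q(z)}b\Big),\qquad J(\beta)=\int w(z)\,\mathrm{e}(\beta\cdot G(z))\,dz.$$
The constant in Lemma \ref{lem:Weyl} is independent of the $q_l$. Keep the $q_l$, $\psi$ and $a/b$ fixed, take a weight of integral one, and let $P\to\infty$ with $Y=b/2$. This gives $S(a/b)\ll b^{-\tau}$ for $b\ge2Q^A$. Taking $\psi=1$, $\alpha=\beta/M$ and $Y=|\beta|/2$ gives $J(\beta)\ll(1+|\beta|)^{-\tau}$ in the same way.

As $\tau\ge2R'+2$, we may complete first the singular integral and then the singular series, with error $O(Y_0^{-1})$. Both converge absolutely, so Fourier inversion identifies the singular integral and the Euler factors with the stated densities. The last two assertions follow from the bound for $S(a/b)$ with $Q=1$.
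\end{proof}

\subsection{Differencing inside a level set}

\begin{proposition}\label{prop:vdC}
Let $w$ be a real smooth compactly supported function on $\RR^N$. For $l\in[u]$, let $\phi_l:\ZZ^N\to[-1,1]$ have period $q_l\le P^{1/2}$. Let $p\le P^{1/(9A)}$ be a prime not dividing $q_1\cdots q_u$, and let $t:\FF_p^N\to[-1,1]$. Then for all $m\in\ZZ^R$,
$$\sum_{f(x)=m}w(x/P)\,t(x)\prod_{l=1}^u\phi_l(x)\ll P^{N-\sum e_j}\big(|\langle t\rangle_{V_m,u}|+p^{-1}\big)^{1/2^u}.$$
\end{proposition}
\begin{proof}
For $0\le i\le u$ put $g_i(x)=w(x/P)t(x)\prod_{l>i}\phi_l(x)$ and
$$S_i=\sum_{\substack{x,h_1,\dots,h_i\\G^q(x,h)=(m,0)}}\ \prod_{I\subset[i]}g_i\Big(x+\sum_{l\in I}q_lh_l\Big).$$
We wish to bound $S_0$. Let $i<u$ and $q=q_{i+1}$. The factors $\phi_{i+1}$ in $S_i$ depend only on the pair $(x\bmod q,h)$. By Cauchy--Schwarz we have $S_i^2\le A_iS_{i+1}$, where $A_i$ is the number of such pairs which occur.

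Each of these pairs gives $\gg(P/q)^N$ vectors $x'\equiv x\bmod q$ with $|x'|\le P$. They satisfy $G^q_{j,I}(x',h)=0$ for $|I|=e_j$, since these forms do not involve $x$. For $|I|<e_j$ we have $M_{j,I}\ge q$, and $G^q_{j,I}(x',h)$ lies in a fixed class modulo $q$, so it takes $O(M_{j,I}/q)$ values. By Proposition \ref{prop:circle}, each value of $G^q$ is attained $O(\Pi_i)$ times. Therefore
$$A_i\ll(q/P)^N\,\Pi_i\prod_{|I|<e_j}(M_{j,I}/q)=\Pi_i^2/\Pi_{i+1}.$$
It follows that $(S_0/\Pi_0)^{2^u}\ll S_u/\Pi_u$.

We evaluate $S_u$ by Proposition \ref{prop:circle}, taking for $\psi=\psi_p$ the product of the factors $t$. This gives $S_u/\Pi_u\ll|\fS_p(m,0)|+P^{-1/8}$. Modulo $p$, rescaling the $h_l$ identifies $G^q$ with $G$ up to units. Of the $p^{N'-R'}(1+O(p^{-2}))$ solutions modulo $p$, only $O(p^{N'-R'-1})$ are singular, by Lemma \ref{lem:rank}. By Hensel's lemma, each non-singular solution $z$ contributes $p^{R'-N'}\psi(z)$ to $\fS_p$. Taking $\psi=1$ here shows that the singular classes carry total density $O(1/p)$. Hence $\fS_p(m,0)=\langle t\rangle_{V_m,u}+O(1/p)$.
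\end{proof}

\section{Proof of results}\label{sec:proofs}

We shall use Bhargava's form \cite[Thm.~3.3]{Bha14} of the Ekedahl sieve. If $g_1,g_2\in\OO[x_0,\dots,x_n]$ are coprime over $k$, then their norms to $\QQ$ are coprime polynomials on $\OO^{n+1}\cong\ZZ^{\kappa(n+1)}$. Applied to these norms, the sieve gives
\begin{equation}\label{eqn:Ekedahl}
\#\left\{x\in\OO^{n+1}:\begin{array}{l}|x|\le P,\ \ \fp\mid g_1(x)\text{ and }\fp\mid g_2(x)\\\text{for some $\fp$ with }\Norm\fp>M\end{array}\right\}\ll P^{\kappa(n+1)}\big(M^{-1/\kappa}+P^{-1}\big).
\end{equation}

Until \S\ref{sec:power} we assume (M) and (S), and prove the lower bound in Theorem \ref{thm:main}(1). The upper bound is \eqref{eqn:LS}. By \cite[Thm.~1.3]{LS16} we may suppose that $r\ge1$.

\subsection{Local conditions}\label{sec:local}
Let $x^0\in\OO^{n+1}$ represent a point as in (S). The fibres over a neighbourhood of this point are geometrically integral, so $F_j(x^0)\ne0$. We rescale so that $F_j(x^0)=1$, and choose a positive integer $c$ such that each $cF_j$ has coefficients in $\OO$. In a $\ZZ$-basis of $\OO$, the map $cF$ becomes a system $f$ of $R=\kappa r$ forms in $\kappa(n+1)$ variables. Over $\overline\QQ$ it is the product of the conjugates of $cF$, so $\sigma(f)=\sigma(F)$. We take
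$$u=3\kappa d+2.$$
Then $\rho\le2^{4\kappa d+2}$, so \eqref{eqn:rank} holds, as does the hypothesis of Proposition \ref{prop:tower}.

By (M), the smooth locus of $\pi$ meets the fibre over the generic point of each component of $D(\pi)$. So for each $j$ there is a connected Galois \'etale cover $Y_j\to U_j$ of a dense open subset of the cone $\{F_j=0\}$ over $\bar k$, such that $Y_j\to\PP^n$ lifts to the smooth locus of $\pi$. Proposition \ref{prop:tower} provides covers $Z_{j,0}\to\dots\to Z_{j,r}\to U'_j$. Let $\ell_0$ be the number of roots of unity in $k$. We use one $\ell$ for all $j$, divisible by $4\ell_0$, and one field $L$, Galois over $k$ and containing $\mu_\ell$. Put $\gamma=[L:k]$.

Let $S$ be a large finite set of rational primes, containing those which divide $c\ell$ or ramify in $L$. For $\fp$ not above $S$, call a non-zero $\xi\in\FF_\fp^{n+1}$ \emph{good} if the fibre over every lift of $\xi$ has a $k_\fp$-point. By Hensel's lemma,
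\begin{equation}\label{eqn:good}
\text{$\xi$ is good if $\nu_{Y_j}(\xi)>0$ at some $\fP\mid\fp$ with $\FF_\fP=\FF_\fp$.}
\end{equation}

\begin{lemma}\label{lem:local}
There are coprime forms $g_1,g_2$ and, for $\fp$ not above $S$, sets $\cG_0(\fp),\dots,\cG_r(\fp)$ of good vectors outside $\Sigma(F)$, with the following properties.
\begin{enumerate}
\item The set $\cG_0(\fp)$ consists of all $\xi$ with $\prod_jF_j(\xi)\ne0$ and $(g_1(\xi),g_2(\xi))\ne0$. It is non-empty, of density $1-r/\Norm\fp+O(\Norm\fp^{-3/2})$.
\item For $j\ge1$ and $\xi\in\cG_j(\fp)$, we have $F_i(\xi)=0$ if and only if $i=j$. The density $\omega(\fp)$ of $\bigcup_{j\ge1}\cG_j(\fp)$ is $O(1/\Norm\fp)$, and
$$\sum_{\Norm\fp\le y}\omega(\fp)=(r-\Delta(\pi))\log\log y+O(1).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Apply \cite[Prop.~4.1]{LS16} over $\PP^n\setminus D(\pi)$. It shows that all vectors off $D(\pi)$ are good, outside a cone of codimension at least two. Choose $g_1,g_2$ vanishing on this cone and on $\Sigma(F)$. The density in (1) follows from Lang--Weil.

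For (2), choose a dense open subset of the $j$th component of $D(\pi)$ over which $\pi$ is flat, and which avoids $\Sigma(F)$ and the other components. Let $\cG_j(\fp)$ consist of the vectors above its $\FF_\fp$-points with split fibre. These are good, by Lang--Weil and Hensel's lemma. By \cite[Prop.~3.7]{LS16}, the closed points with split fibre on a component $D$ form a frobenian set of density $\delta_D(\pi)$. Hence \cite[Lem.~3.3]{LS16} gives
$$\sum_\fp\omega(\fp)\Norm\fp^{-s}=(r-\Delta(\pi))\log(1/s)+O(1)\qquad\text{as }s\to0^+.$$
Take $s=1/\log y$ and use $\omega(\fp)\ll1/\Norm\fp$.
\end{proof}

Choose an integer $W_0$, whose set of prime factors is $S$, with the following property. If $\fp\mid W_0$ and $x\in\OO_\fp^{n+1}$ satisfies $x\equiv x^0\bmod W_0$, then $x$ has the same content as $x^0$, the fibre over $x$ has a $k_\fp$-point, and each $F_j(x)$ is the $\gamma\ell$th power of a unit. Choose also a non-zero smooth function $w:k_\infty^{n+1}\to[0,1]$, supported so close to $x^0$ that on its support the $F_j$ are close to $1$ and the fibres are solvable at the infinite places. Both choices are possible by (S) and the implicit function theorem.

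Consider Proposition \ref{prop:circle} with $i=0$, the weight $w$ and the class $x^0\bmod W_0$. The densities $\fJ$ and $\fS_p$, for $p\in S$, are continuous, non-negative and not identically zero. So there are a multiple $W$ of $W_0$ with the same prime factors, and points $m^*\in\OO^r$ and $m^\infty\in k_\infty^r$, such that these densities are $\gg1$ for the equation $F(x)=m$ whenever
\begin{equation}\label{eqn:m}
m\equiv m^*\bmod W,\qquad(m_j/P^{d_j})_j\text{ lies in a fixed small neighbourhood of }m^\infty.
\end{equation}
For such $m$, each $m_j$ is totally positive and is the $\gamma\ell$th power of a unit at every $\fp\mid W$.

\subsection{The lower bound}
A \emph{datum} is a pair $(\fq,\xi)$, where $\fq$ is a square-free ideal coprime to $W$, and $\xi\in(\OO/\fq)^{n+1}$ reduces into $\bigcup_{j=0}^r\cG_j(\fp)$ for every $\fp\mid\fq$. For $j\geq 1$, let $\fs_j$ be the product of those $\fp\mid\fq$ for which $\xi\bmod\fp\in\cG_j(\fp)$. We call the datum \emph{admissible} if each $\fs_j$ is trivial in the narrow ray class group $\mathrm{Cl}_W$ of modulus $W$, and the $\ell_0$th power residue symbols satisfy
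\begin{equation}\label{eqn:admissible}
\leg{F_i(\xi)}{\fs_j}_{\!k}=1\qquad(i\ne j).
\end{equation}
Given $\theta>0$, let $\cX(\fq,\xi)$ be the set of $x\in\OO^{n+1}$ such that
\begin{itemize}
\item $w(x/P)>0$, $x\equiv x^0\bmod W_0$ and $x\equiv\xi\bmod\fq$;
\item for each $j$ and each $\fp\mid F_j(x)\fs_j^{-1}$, we have $\Norm\fp>P^\theta$ and $x\bmod\fp$ is good.
\end{itemize}

\begin{proposition}\label{prop:key}
There are constants $0<\eta<\theta$ such that, for large $P$ and uniformly over admissible data with $\Norm\fq\le P^\eta$,
$$\#\cX(\fq,\xi)\gg\frac{P^{\kappa(n+1)}}{\Norm\fq^{n+1}(\log P)^r}.$$
\end{proposition}

We prove this in \S\ref{sec:key}. First we deduce the lower bound from it.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $\Lambda$ be a large constant, and let $P$ be large in terms of $\Lambda$. Implied constants will be independent of $\Lambda$, and all primes considered are coprime to $W$.

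Put $\mathcal A=\mathrm{Cl}_W^r\times\mu_{\ell_0}^{r(r-1)}$. To a pair $(\fp,\xi)$ with $\xi\in\cG_j(\fp)$ and $j\ge1$ we attach the weight $\Norm\fp^{-n-1}$ and a label in $\mathcal A$. The label has the class of $\fp$ in position $j$ and the symbols $(F_i(\xi)/\fp)_k$ in positions $(i,j)$, and is trivial elsewhere. A datum is admissible exactly when the product of its labels is trivial.

Discard all pairs whose label has finite total weight, the total being taken over all primes. This changes $\sum\omega(\fp)$ by $O(1)$. Let $\mathcal A'$ be the subgroup generated by the remaining labels. For a small $\eta'>0$, make a random choice independently at each $\fp$ with $\Lambda<\Norm\fp\le P^{\eta'}$: either omit $\fp$, with weight $1$, or take one of the remaining pairs $(\fp,\xi)$, with its weight. By Lemma \ref{lem:local}, the total weight of all choices is $\gg(\log P/\log\Lambda)^{r-\Delta(\pi)}$.

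Let $\chi$ be a non-trivial character of $\mathcal A'$. Its expected value on the product of the chosen labels is
$$\ll\exp\Big(-\sum_{(\fp,\xi)}\Norm\fp^{-n-1}\big(1-\operatorname{Re}\chi(\text{label of }(\fp,\xi))\big)\Big),$$
which tends to zero as $P\to\infty$. So the product is trivial with probability $1/|\mathcal A'|+o(1)$. The expected value of $\log\Norm(\fs_1\cdots\fs_r)$ is $O(\eta'\log P)$. If $\eta'$ is small in terms of $\eta$ and $|\mathcal A|$, then Markov's inequality shows that, with probability $\gg1$, the product is trivial and also $\Norm(\fs_1\cdots\fs_r)\le P^{\eta/2}$.

Complete each such choice to an admissible datum by adding an arbitrary element of $\cG_0(\fp)$ at every $\fp$ with $\Norm\fp\le\Lambda$. The resulting sets $\cX(\fq,\xi)$ are disjoint. By Lemma \ref{lem:local} and Proposition \ref{prop:key}, their union $\cX$ satisfies
\begin{equation}\label{eqn:X}
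\#\cX\gg(\log\Lambda)^{-2r}\,\frac{P^{\kappa(n+1)}}{(\log P)^{\Delta(\pi)}}.
\end{equation}

The fibre over $x\in\cX$ is everywhere locally solvable unless some $\fp$ with $\Norm\fp>\Lambda$ divides both $g_1(x)$ and $g_2(x)$. To remove these $x$ we combine \eqref{eqn:Ekedahl} with an upper bound sieve, following an idea of Pagano and Sofos (see \cite[\S2]{Sof26}). By \eqref{eqn:Ekedahl}, we may ignore the primes with $\Norm\fp>(\log P)^{\kappa(r+1)}$. Fix a smaller $\fp$. Modulo each prime $\mathfrak l\neq\fp$ with $\Norm\mathfrak l\le P^{\eta'}$, the set $\cX$ avoids all zeros of $\prod F_j$ outside $\bigcup_{j\ge1}\cG_j(\mathfrak l)$. These have density $r/\Norm\mathfrak l-\omega(\mathfrak l)+O(\Norm\mathfrak l^{-3/2})$. The upper bound sieve \cite[Ch.~6]{FI10} therefore shows that
$$\#\{x\in\cX:\fp\mid g_1(x),\ \fp\mid g_2(x)\}\ll\frac{P^{\kappa(n+1)}}{\Norm\fp^2(\log P)^{\Delta(\pi)}}.$$
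We have $\sum_{\Norm\fp>\Lambda}\Norm\fp^{-2}\ll1/\Lambda$. In view of \eqref{eqn:X}, at most half of $\cX$ is removed once $\Lambda$ is large enough.

All $x\in\cX$ have the same content and satisfy $|x/P-x^0|\ll1$ with a small constant. So each projective point arises $O(1)$ times. Since $H(x)\ll P^\kappa$, we conclude by taking $P$ to be a small multiple of $B^{1/\kappa}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}
We shall choose an integer $K$, then $\theta$, and finally $\eta$. A quantity is called \emph{negligible} if it is $O(P^{C_1\eta-c_1})$ with $C_1,c_1>0$ independent of $\eta$. We use repeatedly that an ideal $\fR$ of $\OO_L$ has a $\ZZ$-basis of elements of size $\asymp\Norm\fR^{1/(\gamma\kappa)}$. In particular it has $O(T^{\gamma\kappa}/\Norm\fR)$ non-zero elements of size at most $T$, and $O(1)$ balanced generators.

\subsubsection{The values of $F$}
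Let $s_j\equiv1\bmod W$ be a balanced, totally positive generator of $\fs_j$, and put $\fq_j=\fq\fs_j^{-1}$. We shall solve $F(x)=m$, where
$$m_j=s_jy_j,\qquad y_j=\Norm_{L/k}(z_j),\qquad z_j=z_{j,1}\cdots z_{j,K},\qquad z_{j,l}\in\OO_L.$$
Fix an even integer $K\ge72\kappa dA$, and put $\lambda_j=d_j/(\gamma K)$. A \emph{cell} consists of the following choices for each $j$.
\begin{itemize}
\item Powers of two $T_{j,1},\dots,T_{j,K-1}\in[P^{\lambda_j(1-1/(2K))},P^{\lambda_j}]$. We then fix $T_{j,K}\in k_\infty$ with $s_j(T_{j,1}\cdots T_{j,K})^\gamma=m_j^\infty P^{d_j}$.
\item Invertible classes $\zeta_{j,1},\dots,\zeta_{j,K}$ modulo $W\fq_j\OO_L$ such that $s_j\Norm_{L/k}(\prod_l\zeta_{j,l})$ is congruent to $m_j^*$ modulo $W$ and to $F_j(\xi)$ modulo $\fq_j$.
\end{itemize}
Each $T_{j,l}$ is balanced, with $P^{\lambda_j/2}\le|T_{j,l}|\ll P^{3\lambda_j/2}$. Put $\varphi_j=\#(\OO_L/\fq_j\OO_L)^\times$. Since $m_j^*$ is a $\gamma$th power modulo $W$ and $\fq_j$ is unramified in $L$, there are at least $\varphi_j^K/\Norm\fq_j$ choices for the classes.

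Given a cell, let $\cZ_{j,l}$ be the set of $z\in\OO_L$ in the class $\zeta_{j,l}$ such that $|z/T_{j,l}-1|<\varepsilon$, and such that $\Norm_{L/\QQ}(z)$ is square-free and has no prime factor up to $P^\theta$. Here $\varepsilon$ is a constant, small enough to ensure \eqref{eqn:m}. If $\theta$ is small, and $\eta$ is small in terms of $\theta$, then the fundamental lemma of the sieve \cite[Ch.~6]{FI10} gives
\begin{equation}\label{eqn:Z}
\#\cZ_{j,l}\gg\frac{|T_{j,l}|^{\gamma\kappa}}{\varphi_j\log P}.
\end{equation}
Indeed, after sifting, the square-free condition removes only $O(|T_{j,l}|^{\gamma\kappa}P^{-\theta})$ elements. Each $z\in\cZ_{j,l}$ has $O(1)$ prime factors $\fP$. They have degree one, and their norms lie in $(P^\theta,P^{1/(36A)}]$.

Summing over cells, the number of tuples $(z_{j,l})$ is
$$\gg\prod_j(\log P)^{K-1}\,\frac{\varphi_j^K}{\Norm\fq_j}\cdot\frac{P^{\kappa d_j}/\Norm\fs_j}{(\varphi_j\log P)^K}=\frac{P^{\kappa d}}{(\Norm\fq\,\log P)^r},$$
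and each $m$ arises $O(1)$ times. We now fix a cell, and choose the $z_{j,l}\in\cZ_{j,l}$ independently and uniformly. It suffices to prove that
\begin{equation}\label{eqn:goal}
\EE\,\#\{x\in\cX(\fq,\xi):F(x)=m\}\gg P^{\kappa(n+1-d)}\Norm\fq^{r-n-1}.
\end{equation}
Call a tuple \emph{separated} if the integers $\Norm_{L/\QQ}(z_{j,l})$ are pairwise coprime. By \eqref{eqn:Z}, this fails with negligible probability. For $0\le i\le r$ put
$$\Phi_i=\prod_{j=1}^r\prod_{l=1}^K\prod_{\fP\mid z_{j,l}}\nu_{Z_{j,i}}(m\bmod\fP).$$

\subsubsection{Summing over a level set}
Fix a separated tuple. Let $\psi$ be the indicator function of the conditions $x\equiv x^0\bmod W_0$ and $x\equiv\xi\bmod\fq$. We first claim that
\begin{equation}\label{eqn:Birch}
\sum_{F(x)=m}w(x/P)\psi(x)\gg P^{\kappa(n+1-d)}\Norm\fq^{r-n-1}.
\end{equation}
Apply Proposition \ref{prop:circle}. The densities at $S$ and at infinity are $\gg1$ by \eqref{eqn:m}. For $p\notin S$, the density $\fS_p$ is a product of densities at the primes $\fp\mid p$. If $\fp\mid\fq$, then $\xi$ is a non-singular solution modulo $\fp$, and the density is $\Norm\fp^{r-n-1}$. If $\fp\nmid\fq$, the density is $1+O(p^{-2})$, as one sees by integrating the estimate for $\psi_p=1$ over the other primes above $p$. Since $S$ is large and $\eta$ is small, \eqref{eqn:Birch} follows.

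Now insert the bounded weight $\prod_j\prod_{\fP\mid z_j}\nu_{Y_j}(x\bmod\fP)$ into the sum \eqref{eqn:Birch}. By \eqref{eqn:good}, every $x$ which then contributes lies in $\cX(\fq,\xi)$. We replace the factors $\nu_{Y_j}(x\bmod\fP)$ by $\nu_{Z_{j,0}}(m\bmod\fP)$, one prime $\fP$ at a time.

Each error is a sum as in Proposition \ref{prop:vdC}, up to a bounded factor, with $p=\Norm\fP$ and $t=\nu_{Y_j}-\nu_{Z_{j,0}}(m)$. Indeed, the norms of the other primes have product $O(P^{\kappa d})$. They can be grouped into at most $3\kappa d$ moduli in $[P^{1/3},P^{1/2}]$ and one smaller modulus, and $\psi$ accounts for one more. The set of cubes modulo $p$ is the product of the sets of cubes modulo the primes of $k$ above $p$. So Proposition \ref{prop:tower}(1) bounds $\langle t\rangle_{V_m,u}$ by $O(P^{-\theta/2})$. We conclude that
$$\#\{x\in\cX(\fq,\xi):F(x)=m\}\gg P^{\kappa(n+1-d)}\Norm\fq^{r-n-1}(\Phi_0-\text{negligible}).$$
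Thus \eqref{eqn:goal} will follow from $\EE\,\Phi_0\gg1$.

\subsubsection{Passing down the tower}
We next show that $\EE(\Phi_{i-1}-\Phi_i)$ is negligible for $1\le i\le r$. Fix the $z_{j,l}$ with $j\ne i$; we may assume that their norms are pairwise coprime. Write $y_i=ab$, where $a$ is the norm of the product of the first $K/2$ factors of $z_i$, and $b$ is the norm of the rest. These are balanced, of sizes $X_1,X_2\gg P^{1/4}$. By \eqref{eqn:Z}, they take any given values with probabilities at most $P^{O(\eta)}X_1^{-\kappa}$ and $P^{O(\eta)}X_2^{-\kappa}$ respectively.

The factors with $j=i$ are the same in $\Phi_{i-1}$ and $\Phi_i$, and each depends on a single $z_{i,l}$. We replace the factors with $j\ne i$ one at a time. Each error has the form
$$\sum_{a,b\in\OO}\alpha(a)\beta(b)\,t(s_iab)\,\phi(ab),\qquad\alpha\ll P^{O(\eta)}X_1^{-\kappa},\quad\beta\ll P^{O(\eta)}X_2^{-\kappa}.$$
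Here $t$ is as in Proposition \ref{prop:tower}(2) at a prime $\fP$, and $\phi$ is a product of bounded periodic functions to the other primes. By Cauchy--Schwarz in $a$, the square of this sum is
$$\ll P^{O(\eta)}X_1^{-\kappa}X_2^{-2\kappa}\sum_{|b|,|b'|\ll X_2}\Big|\sum_aw_1(a/X_1)\,t(s_iab)t(s_iab')\,\phi(ab)\phi(ab')\Big|,$$
for a fixed smooth weight $w_1$. The primes in $\phi$ can be grouped into $4u$ moduli of size at most $P^{1/9}$. Apply Proposition \ref{prop:vdC} to the inner sum, with $R=0$, and with $X_1$ and $4u$ in place of $P$ and $u$. Since $X_2\ge\Norm\fP$, the elements $s_ib$ and $s_ib'$ fall into each class modulo $\fP$ with frequency $O(1/\Norm\fP)$. H\"older's inequality and Proposition \ref{prop:tower}(2) now show that the error is negligible.

It remains to prove that $\EE\,\Phi_r\gg1$. Fix $z_j$ and $\fP\mid z_j$. The $y_i$ with $i\ne j$ are independent, and the distribution of each is at most $P^{O(\eta)}$ times the uniform distribution on a box of side greater than $\Norm\fP$. So $m\bmod\fP\notin U'_j$ with negligible probability. By Proposition \ref{prop:tower}(3), it suffices to show that
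\begin{equation}\label{eqn:Kummer}
\EE\prod_{j}\prod_{i\ne j}\prod_{\fP\mid z_j}\ \sum_{a\bmod\ell}\leg{m_i}{\fP}^a\gg1.
\end{equation}
Here the symbols are $\ell$th power residue symbols in $L$, and their values on non-separated tuples are immaterial.

\subsubsection{The Kummer conditions}
We use the method of linked variables of Heath-Brown \cite{HB93} and Fouvry--Kl\"uners \cite{FK07}, with a bilinear estimate in the style of \cite{FIMR13}. Split the expectation according to the number of prime factors of each $z_{j,l}$, order these factors by norm, and expand the product. We obtain $O(1)$ terms. Each is specified by exponents $a(i,\fP)$, one for each $i\ne j$ and each position of a prime $\fP$ in $z_j$.

For $\sigma\in\Gal(L/k)$, let $\epsilon(\sigma)\in(\ZZ/\ell\ZZ)^\times$ describe the action of $\sigma^{-1}$ on $\mu_\ell$. Call a term \emph{linked} if, for some $i\ne j$ and some positions $\fP\mid z_j$ and $\fP'\mid z_i$, the exponents $a=a(i,\fP)$ and $a'=a(j,\fP')$ satisfy $a\epsilon(\sigma)+a'\ne0$ for some $\sigma$.

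\medskip\noindent\emph{Unlinked terms.} In such a term $a(i,\fP)=a_{ij}$ depends only on $i$ and $j$. Moreover $a_{ji}=-a_{ij}$, and $\ell/\ell_0$ divides $a_{ij}$. As all the $\fP$ have degree one, the term is a product of powers of the quantities
$$\leg{m_i}{y_j}_{\!k}\leg{m_j}{y_i}_{\!k}^{-1}=\leg{m_i}{m_j}_{\!k}\leg{m_j}{m_i}_{\!k}^{-1}=1.$$
The first equality is \eqref{eqn:admissible}. The second is the reciprocity law, since the $m_j$ are totally positive and are $\ell$th powers at the primes dividing $\ell$. So each unlinked term is equal to $1$ on separated tuples. The term with all exponents zero is unlinked.

\medskip\noindent\emph{Linked terms.} Let $z\in\cZ_{j,l}$ and $z'\in\cZ_{i,l'}$ be the factors containing the linked primes. Fix all other factors, and fix also the ideals $\fR=(z)\fP^{-1}$ and $\fR'=(z')\fP'^{-1}$. The only symbols which depend on both $z$ and $z'$ are $(m_i/\fP)^a$ and $(m_j/\fP')^{a'}$. Up to a function of $z$, the first is
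$$\leg{\Norm_{L/k}z'}{\fP}^a=\prod_\sigma\leg{z'}{\sigma\fP}^{a\epsilon(\sigma)}.$$
Up to a function of $z$, the second is $(m_j/z')^{a'}$, which equals $(z'/m_j)^{a'}$ by reciprocity in $L$. Up to a function of $z'$, this is $\prod_\sigma(z'/\sigma\fP)^{a'}$. We must therefore bound
$$\mathcal B=\sum_z\Big|\sum_{z'}\beta(z')\chi_z(z')\Big|,\qquad\chi_z=\prod_\sigma\leg{\cdot}{\sigma\fP}^{a\epsilon(\sigma)+a'},\quad|\beta|\le1.$$
The primes $\sigma\fP$ are distinct. So $\chi_z$ is completely multiplicative, has period $p=\Norm\fP$, and has mean zero.

Put $X=|T_{j,l}|^{\gamma\kappa}/\Norm\fR$ and $X'=|T_{i,l'}|^{\gamma\kappa}/\Norm\fR'$. Then $X\asymp\Norm\fP$ and $X'\asymp\Norm\fP'$, and there are $O(X)$ values of $z$ and $O(X')$ values of $z'$. Each $p$ arises from $O(1)$ values of $z$. We discard those with $p\mid\Norm\fR'$, at a cost of $O(X')$. Let $h=\lceil3\gamma\kappa/\theta\rceil$. By H\"older's inequality,
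$$\mathcal B^{2h}\ll X^{2h-1}\sum_z\Big|\sum_v\beta_h(v)\chi_z(v)\Big|^2.$$
Here $\beta_h\ll1$ is the $h$-fold multiplicative convolution of $\beta$, and $v$ runs over a box in the lattice $\fR'^h$ whose sides, in a reduced basis, are $\asymp X'^{h/(\gamma\kappa)}\gg X^3$. If $z$ and $\tilde z$ belong to different primes $p$ and $\tilde p$, then $\chi_z\overline{\chi_{\tilde z}}$ has period $p\tilde p\ll X^2$ and mean zero on this lattice. Its sum over the box is thus $O(X'^h/X)$. By the Bombieri--Selberg form of Bessel's inequality, the last sum over $z$ is $O(X'^{2h})$. Hence
$$\mathcal B\ll XX'P^{-\theta/(2h)}.$$
Summing over $\fR$ and $\fR'$ and using \eqref{eqn:Z}, we find that each linked term is negligible.

The left-hand side of \eqref{eqn:Kummer} is therefore at least $1$, up to a negligible error. Taking $\eta$ sufficiently small completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}(2)}\label{sec:power}
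Every point of height at most $B$ has a representative $x\in\OO^{n+1}$ with $|x|\le P$, where $P\asymp B^{1/\kappa}$ \cite[\S13.4]{Ser97}. We show that $O(P^{\kappa(n+1)-1/(8\kappa)})$ such $x$ have everywhere locally solvable fibre. This is clear if (S) fails, for then they all lie on a fixed hypersurface.

Suppose that (M) fails along $\{F_1=0\}$, and scale $F_1$ to have coefficients in $\OO$. By \cite[Thm.~2.8]{LS16} there is a non-constant form $g$, coprime to $F_1$ over $k$, such that the fibre over $x$ has no $k_\fp$-point if $v_\fp(F_1(x))=1$ and $\fp\nmid g(x)$. (We multiply $g$ by a constant to cover the finitely many bad primes.) We may assume that $F_1(x)\ne0$. Then $(F_1(x))=\fa\mathfrak b$, where $\mathfrak b$ is squareful and $\fa$ is a square-free divisor of $g(x)$.

By \eqref{eqn:Ekedahl}, we may assume that all prime factors of $\fa$ have norm at most $P^{1/8}$. If $\Norm\fa>P^{1/4}$, then $F_1(x)$ and $g(x)$ have a square-free common divisor $\fa'$ with $P^{1/4}<\Norm\fa'\le P^{3/8}$. The number of such $x$ is
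$$\ll P^{\kappa(n+1)}\sum_{\Norm\fa'>P^{1/4}}(\Norm\fa')^{-2+\varepsilon}\ll P^{\kappa(n+1)-1/4+\varepsilon}.$$
If $\Norm\fa\le P^{1/4}$, then there are $O(P^{\kappa d_1/2+1/8+\varepsilon})$ possible values of $F_1(x)$. By Proposition \ref{prop:circle}, applied to $F_1$ alone, each is attained $O(P^{\kappa(n+1-d_1)})$ times. Both contributions are acceptable. \qed

\subsection{Proofs of Theorem \ref{thm:snc} and Corollary \ref{cor:Serre}}
If $D(\pi)$ has strict normal crossings, then the cone $\Sigma(F)$ meets $\{F=0\}$ at most in the origin. Hence $\dim\Sigma(F)\le r\le d$, and Theorem \ref{thm:snc} follows from Theorem \ref{thm:main}.

For the corollary, let $\pi$ be a smooth compactification of the fibre product over $U$ of Severi--Brauer schemes representing the elements of $\br$. Its fibres over $U$ are smooth and satisfy the Hasse principle. By the proof of \cite[Thm.~5.10]{LS16}, we have $\delta_D(\pi)=1/|\partial_D\br|$ for all $D$. So (M) and (S) hold, and Theorem \ref{thm:main} applies. The points outside $U$ contribute $O(B^n)$. \qed

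\section{Examples and applications}\label{sec:examples}

In the first two examples, $\pi$ is the projection to $\PP^n$ of a desingularisation of the given hypersurface in $\PP^n\times\PP^2$, chosen to be an isomorphism over the smooth locus. The coefficients are forms of one degree which together define a smooth complete intersection, and we assume (S).

\subsection{Families of plane curves}

\begin{example}[Fermat curves]
Let $e\ge2$ and consider
$$F_1(x)y_1^e+F_2(x)y_2^e+F_3(x)y_3^e=0.$$
Then $D(\pi)=\{F_1F_2F_3=0\}$. The splitting field over $\{F_1=0\}$ is that of $y^e+F_2/F_3$. As $F_2/F_3$ has a simple zero there, the Galois groups are those of \cite[\S5.4]{LS16}. Theorem \ref{thm:main} gives the order of magnitude of $\Nloc(\pi,B)$ once $n$ exceeds a bound which is independent of $e$. For instance, $\Delta(\pi)=3(1-1/e)$ if $\mu_e\subset k$. The case $e=2$, $k=\QQ$ is treated in \cite{DaS25}.

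If the $F_j$ are the coordinates on $\PP^2$, then $\sigma(F)=\infty$. So the bounds of \cite[\S5.4]{LS16} are sharp over every number field. Over $\QQ$ this is known from \cite{KPSS25}.
\end{example}

\begin{example}[Symmetric splitting groups]
Let $e\ge3$ and consider
$$\sum_{i=0}^eg_i(x)\,y_1^iy_2^{e-i}=F(x)\,y_3^e,$$
with $n$ large. Over the generic point of $\{F=0\}$ the total space is regular, and the fibre is geometrically a union of $e$ distinct lines. By Lemma \ref{lem:Lefschetz}, the map $(g_0,\dots,g_e)$ from the cone $\{F=0\}$ to $\Aff^{e+1}$ has geometrically integral fibres. The lines are therefore permuted by the full symmetric group $S_e$.

The binary forms of degree $e$ which are proper powers have codimension at least two. Hence the fibres over all other codimension one points are split. Counting permutations without fixed points, we obtain
$$\Nloc(\pi,B)\asymp\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}},\qquad\Delta(\pi)=\sum_{i=0}^e\frac{(-1)^i}{i!}.$$
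\end{example}

\subsection{A solvable singular fibre is not enough}
The following construction is based on Iskovskikh's counterexample to the Hasse principle \cite{Isk71}.

\begin{proof}[Proof of Proposition \ref{prop:counter}]
Let $U$ be the variety over $\QQ$ given by
$$y_1^2+z_1^2=t(3-s^2)\ne0,\qquad y_2^2+z_2^2=t(s^2-2)\ne0,$$
and let $\pi:X\to\PP^1$ be a smooth compactification of $t:U\to\Gm$. The fibres $U_t$ are smooth and geometrically integral. There is a section over $\QQ(i)$, so (M) holds.

The variety $U$ is everywhere locally solvable: take $(s,t)=(3/2,1)$ over $\RR$, $(s,t)=(1,1)$ over $\QQ_p$ for odd $p$, and $(s,t)=(0,-1)$ over $\QQ_2$. The image of $U(\QQ_v)$ under $t$ is stable under multiplication by non-zero squares, and $\pi(X(\QQ_v))$ is closed. Hence the fibre over $0$ is everywhere locally solvable.

Suppose that $U_t$ is everywhere locally solvable for some $t\in\QQ^\times$. Adding the two equations over $\RR$ gives $t>0$. For any $s\in\QQ_p$, one of $3-s^2$ and $s^2-2$ has even valuation. So $v_p(t)$ is even for all $p\equiv3\bmod4$, and $t$ is a sum of two rational squares. It follows that, for some $s\in\QQ_2$, both $3-s^2$ and $s^2-2$ are norms from $\QQ_2(i)$. Their odd parts are then $1$ modulo $4$. But the odd part of $s^2-2$ is $3$ modulo $4$ if $s$ is a unit, and that of $3-s^2$ is $3$ modulo $4$ otherwise. This is a contradiction.

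For all but finitely many $t$, the fibre $\pi^{-1}(t)$ is smooth and contains $U_t$ as a dense open subset. Such a fibre has a $\QQ_v$-point only if $U_t$ does. Hence $\Nloc(\pi,B)$ is bounded.
\end{proof}

\begin{thebibliography}{KPSS25}

\bibitem[Bha14]{Bha14} M. Bhargava, The geometric sieve and the density of squarefree values of invariant polynomials. arXiv:1402.0031.

\bibitem[Bir62]{Bir62} B. J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. Ser. A} \textbf{265} (1962), 245--263.

\bibitem[BHB17]{BHB17} T. D. Browning and D. R. Heath-Brown, Forms in many variables and differing degrees. \emph{J. Eur. Math. Soc.} \textbf{19} (2017), 357--394.

\bibitem[CKR25]{CKR25} S. Chan, P. Koymans and N. Rome, Serre's problem for multiple conics. arXiv:2504.21792.

\bibitem[DaS25]{DaS25} M. Da Silva, Solubility of a family of conics with polynomial coefficients in many variables. arXiv:2511.20282.

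\bibitem[Dav05]{Dav05} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed. Cambridge University Press, 2005.

\bibitem[DLS25]{DLS25} K. Destagnol, J. Lyczak and E. Sofos, Local solubility in generalised Ch\^atelet varieties. arXiv:2504.11388.

\bibitem[FK07]{FK07} \'E. Fouvry and J. Kl\"uners, On the $4$-rank of class groups of quadratic number fields. \emph{Invent. Math.} \textbf{167} (2007), 455--513.

\bibitem[FKM13]{FKM13} \'E. Fouvry, E. Kowalski and Ph. Michel, An inverse theorem for Gowers norms of trace functions over $\FF_p$. \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{155} (2013), 277--295.

\bibitem[FI10]{FI10} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}. American Mathematical Society, 2010.

\bibitem[FIMR13]{FIMR13} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, The spin of prime ideals. \emph{Invent. Math.} \textbf{193} (2013), 697--749.

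\bibitem[GM88]{GM88} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}. Springer, 1988.

\bibitem[GR90]{GR90} S. W. Graham and C. J. Ringrose, Lower bounds for least quadratic non-residues. In \emph{Analytic number theory}, Progr. Math. \textbf{85}, Birkh\"auser, 1990, 269--309.

\bibitem[EGA]{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie. \emph{Publ. Math. IH\'ES} \textbf{28} (1966).

\bibitem[Guo95]{Guo95} C. R. Guo, On solvability of ternary quadratic forms. \emph{Proc. London Math. Soc.} \textbf{70} (1995), 241--263.

\bibitem[HB78]{HB78} D. R. Heath-Brown, Hybrid bounds for Dirichlet $L$-functions. \emph{Invent. Math.} \textbf{47} (1978), 149--170.

\bibitem[HB93]{HB93} D. R. Heath-Brown, The size of Selmer groups for the congruent number problem. \emph{Invent. Math.} \textbf{111} (1993), 171--195.

\bibitem[Hoo93]{Hoo93} C. Hooley, On ternary quadratic forms that represent zero. \emph{Glasgow Math. J.} \textbf{35} (1993), 13--23.

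\bibitem[Isk71]{Isk71} V. A. Iskovskikh, A counterexample to the Hasse principle for a system of two quadratic forms in five variables. \emph{Mat. Zametki} \textbf{10} (1971), 253--257.

\bibitem[Jou83]{Jou83} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}. Birkh\"auser, 1983.

\bibitem[KZ18]{KZ18} D. Kazhdan and T. Ziegler, Extending weakly polynomial functions from high rank varieties. arXiv:1808.09439.

\bibitem[KPSS25]{KPSS25} P. Koymans, R. Paterson, T. Santens and A. Shute, Local solubility of generalised Fermat equations. arXiv:2501.17619.

\bibitem[Lou18]{Lou18} D. Loughran, The number of varieties in a family which contain a rational point. \emph{J. Eur. Math. Soc.} \textbf{20} (2018), 2539--2588.

\bibitem[LM19]{LM19} D. Loughran and L. Matthiesen, Frobenian multiplicative functions and rational points in fibrations. arXiv:1904.12845.

\bibitem[LRS22]{LRS22} D. Loughran, N. Rome and E. Sofos, The leading constant for rational points in families. arXiv:2210.13559.

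\bibitem[LS16]{LS16} D. Loughran and A. Smeets, Fibrations with few rational points. \emph{Geom. Funct. Anal.} \textbf{26} (2016), 1449--1482.

\bibitem[Sch14]{Sch14} D. Schindler, Bihomogeneous forms in many variables. \emph{J. Th\'eor. Nombres Bordeaux} \textbf{26} (2014), 483--506.

\bibitem[Ser90]{Ser90} J.-P. Serre, Sp\'ecialisation des \'el\'ements de $\Br_2(\QQ(T_1,\dots,T_n))$. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{311} (1990), 397--402.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed. Vieweg, 1997.

\bibitem[Sof16]{Sof16} E. Sofos, Serre's problem on the density of isotropic fibres in conic bundles. \emph{Proc. London Math. Soc.} \textbf{113} (2016), 261--288.

\bibitem[Sof26]{Sof26} E. Sofos, Serre's problem on statistics of Brauer symbols. arXiv:2609.13142.

\end{thebibliography}

\end{document}
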